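\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\sep}{\mathrm{s}}

\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{theorem}
\newtheorem{mtheorem}[theorem]{}
\theoremstyle{definition}
\newtheorem{say}[theorem]{}

\title[On retract rationality of conic bundles]{On retract rationality of conic bundles in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

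\begin{abstract}
We prove that in every odd characteristic there are retract rational minimal surfaces whose canonical class has arbitrarily negative self-intersection.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be a field with separable closure $\Bbbk^\sep$.
A variety $X$ over $\Bbbk$ is \textit{stably rational} if $X\times \PP^m$ is rational for some $m$.
It is \textit{retract rational} \cite{Saltman} if the identity map of some dense open subset of $X$ factors through an open subset of an affine space.
The first property implies the second.
A smooth projective geometrically rational surface $X$ is said to be \textit{$H^1$-trivial} if
\[
H^1(\Bbbk',\Pic(X_{\Bbbk^\sep}))=0
\]
for every finite separable extension $\Bbbk'/\Bbbk$.
This condition is necessary for retract rationality.

Conversely, an $H^1$-trivial surface with a rational point is conjectured to be stably rational.
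The conjecture goes back to the work of Colliot-Th\'el\`ene and Sansuc on universal torsors \cite[\S 2.8]{CTS}; see \cite{TY}.
It is enough to consider minimal surfaces.
Such a surface is rational if and only if it has a rational point and $K_X^2\ge 5$ \cite{Isk96}.
The first stably rational minimal surfaces with $K_X^2=4$ were found in \cite{BCTSSD}.
Recently Tschinkel and Zhang \cite{TZ} proved the conjecture for all quartic del Pezzo surfaces in characteristic $0$.

There are many $H^1$-trivial minimal surfaces with $K_X^2<4$.
They include infinite series of conic bundles on which the Galois group acts through a dihedral or a Frobenius group \cite{Yang}.
To our knowledge, none of these surfaces was known to be even retract rational, in any characteristic.
The proofs in \cite{BCTSSD} and \cite{TZ} rest on the rationality of universal torsors, and this property fails in general for $K_X^2\le 2$ \cite{STZ}.

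\begin{mtheorem}{\bf Question.}\label{question}
Does there exist a retract rational minimal geometrically rational surface $X$ with $K_X^2<4$?
Can $K_X^2$ be arbitrarily negative?
\end{mtheorem}

We show that both answers are positive in every odd characteristic.
Our main result proves the retract rational form of the conjecture for a series of conic bundles with unbounded number of degenerate fibers.

\begin{mtheorem}{\bf Theorem.}\label{theorem-additive}
Let $\Bbbk$ be a field of characteristic $p>2$, let $q>1$ be a power of $p$, and let $a,c\in \Bbbk^*$, $b\in \Bbbk$.
Let $X$ be the conic bundle with $K_X^2=7-q$ that compactifies the surface
\begin{equation}\label{equation-additive}
y^2-az^2=x^q-cx-b
\end{equation}
\textup(see \textup{\ref{setup}}\textup).
The following conditions are equivalent:
\begin{enumerate}
\item\label{main-1} $X$ is retract rational,
\item\label{main-2} $X$ is $H^1$-trivial,
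\item\label{main-3} $a$ is a square in the algebra $\Bbbk[T]/(T^{q-1}-c)$.
\end{enumerate}
\end{mtheorem}

Condition \ref{main-3} holds, for instance, if $a=c$.
Both dihedral and Frobenius groups occur here (Examples \ref{example-Frobenius} and \ref{example-dihedral}).
In our second series the degree of the polynomial is prime to the characteristic.

\begin{mtheorem}{\bf Theorem.}\label{theorem-multiplicative}
Let $\Bbbk$ be a field of characteristic $p>2$ and let $b\in\Bbbk^*$.
Let $n\ge 3$ be an odd integer that divides $q+1$ for some power $q$ of $p$.
Then the surface
\begin{equation}\label{equation-multiplicative}
y^2+z^2=x^n-b
\end{equation}
is retract rational.
\end{mtheorem}

\begin{mtheorem}{\bf Corollary.}\label{corollary-degrees}
A retract rational minimal geometrically rational surface $X$ over $\Bbbk$ with $K_X^2=d$ exists in the following cases:
\begin{enumerate}
\item\label{degrees-1}
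$\Bbbk=\Bbbk_0(t)$ and $d=7-q$, where $\Bbbk_0$ is any field of characteristic $p>2$ and $q\ge 5$ is any power of $p$;
\item\label{degrees-2}
$d\le 2$ is any even integer and $\Bbbk=\FF_p(t)$, where $p$ is any prime congruent to $-1$ modulo $4(7-d)$.
\end{enumerate}
These surfaces are not birational to any smooth projective surface $Y$ with $K_Y^2>d$.
All this remains true over the perfect closure of $\Bbbk$.
\end{mtheorem}

The retract rational surfaces of both series satisfy weak approximation (Corollary \ref{corollary-WA}).
We stress that we do not prove their stable rationality.
Our argument uses the Frobenius map, and it leaves Question \ref{question} open in characteristic $0$ (see Remark \ref{remark-char-0}).

The proofs are explicit and do not involve universal torsors.
We deform the variable $x$ in such a way that the right hand side of the equation is multiplied, modulo norms, by a very simple factor.
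With this factor inserted, the equation defines a rational threefold, and the deformation retracts the threefold onto the surface.
Changes of variable that split a conic bundle are a standard tool for proving unirationality (see e.g.\ \cite{Mestre}).
Ours do not split it, but they pass through the generic point of the base.
They rely on the fact that $(x-\theta)(x^q-\theta)$ is a square for every $\theta\in \FF_q$.
The same fact produces the exceptional solutions of B\"uchi's problem in positive characteristic \cite{PPV}.

The implications \ref{main-1}$\Rightarrow$\ref{main-2}$\Rightarrow$\ref{main-3} of Theorem \ref{theorem-additive} follow from the standard facts collected in \S\ref{section-preliminaries}.
The essential one, \ref{main-3}$\Rightarrow$\ref{main-1}, is proved in \S\ref{section-additive}.
Theorem \ref{theorem-multiplicative} is proved in \S\ref{section-multiplicative}, and the corollaries in \S\ref{section-applications}.

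\section{Preliminaries}\label{section-preliminaries}

\begin{say}{\bf Notation.}
From now on $\Bbbk$ has characteristic $p>2$, and $a\in \Bbbk^*$.
\begin{itemize}
\item $q>1$ is a power of $p$.
\item $A[\alpha]:=A[T]/(T^2-a)$ for a $\Bbbk$-algebra $A$, where $\alpha$ is the class of $T$.
\item $w\mapsto \bar w$ is the involution of $A[\alpha]$ over $A$ such that $\bar\alpha=-\alpha$.
\item $\N(w):=w\bar w$, so that $\N(y+\alpha z)=y^2-az^2$.
\end{itemize}
\end{say}

\begin{say}{\bf Conic bundles.}\label{setup}
Let $P\in \Bbbk[x]$ be a monic separable polynomial of odd degree $n$.
Let $U\subset \Aff^3$ be the smooth geometrically integral surface $y^2-az^2=P(x)$.
We write its points over a $\Bbbk$-algebra $A$ as pairs
\[
(x,w)\in A\times A[\alpha],\qquad \N(w)=P(x).
\]
Put $P^*(x_\infty):=x_\infty^{n+1}P(1/x_\infty)$.
This polynomial is separable and vanishes at $0$.
Consider two hypersurfaces in $\Aff^1\times \PP^2$:
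\[
y^2-az^2=P(x)u^2,\qquad y^2-az^2=P^*(x_\infty)u_\infty^2 .
\]
Gluing them by $x_\infty=1/x$, $u_\infty=x^{(n+1)/2}u$, we obtain a smooth projective surface $X=X(a,P)$ that contains $U$, together with a conic bundle $X\to \PP^1$.
The degenerate fibers lie over the roots of $P$ and over $\infty$.
Hence
\[
K_X^2=8-(n+1)=7-n.
\]
The singular point of the fiber over $\infty$ is a $\Bbbk$-point of $X$.
If $a$ is a square, then the conic bundle has a section and $X$ is rational.
In particular, $X_{\Bbbk^\sep}$ is always rational.
\end{say}

\begin{mtheorem}{\bf Lemma.}\label{lemma-minimal}
Assume that $a$ is not a square in $\Bbbk$, $P$ is irreducible, and $n\ge 5$.
Then $X$ is not birational to any smooth projective surface $Y$ with $K_Y^2>K_X^2$.
In particular, $X$ is minimal and is not rational.
\end{mtheorem}

\begin{proof}
The hypotheses are preserved by purely inseparable extensions, so we may assume that $\Bbbk$ is perfect.
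Since $n$ is odd, $a$ is not a square in $\Bbbk[x]/(P)$.
Thus the two components of each degenerate fiber are Galois conjugate and $\rk\Pic(X)=2$.
Moreover, $K_X^2\le 2$.

We use two results of Iskovskikh \cite[\S 2]{Isk96}.
Over a perfect field, a birational map between minimal geometrically rational surfaces is a composition of elementary links.
A link that starts from a conic bundle of Picard rank $2$ with $K^2\le 2$ ends with a conic bundle of Picard rank $2$ with the same $K^2$.
So, if $Y$ is birational to $X$, then a minimal model $Y_{\min}$ of $Y$ satisfies $K_Y^2\le K_{Y_{\min}}^2=K_X^2$.
\end{proof}

The next two lemmas are well known.
For a counterpart of the second one in the setting of finite group actions, see \cite[\S 8]{Prokhorov}.

\begin{mtheorem}{\bf Lemma.}\label{lemma-Brauer}
If $X=X(a,P)$ is retract rational, then it is $H^1$-trivial.
\end{mtheorem}

\begin{proof}
Retract rationality is preserved by field extensions, so it suffices to treat $H^1(\Bbbk,\Pic(X_{\Bbbk^\sep}))$.
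Since $X(\Bbbk)\neq\varnothing$, this group embeds into $\Br(X)/\Br(\Bbbk)$ by the Hochschild--Serre spectral sequence.

Let $U_0\subset X$ and $V\subset \PP^m$ be dense open subsets, and let $\iota: U_0\to V$ and $r:V\to U_0$ satisfy $r\circ\iota=\mathrm{id}$.
As a map to $X$, the morphism $r$ extends to an open subset $V'\subset\PP^m$ whose complement has codimension at least $2$.
By purity \cite{Cesnavicius} we have $\Br(V')=\Br(\PP^m)=\Br(\Bbbk)$.
Therefore, for any $\beta\in \Br(X)$, the class $\beta|_{U_0}=\iota^*r^*\beta$ is constant.
The restriction $\Br(X)\to\Br(U_0)$ is injective, so $\beta$ is constant.
\end{proof}

\begin{mtheorem}{\bf Lemma.}\label{lemma-three-roots}
Assume that $a$ is not a square in $\Bbbk$ and $P$ has three distinct roots in $\Bbbk$.
Then $H^1(\Bbbk,\Pic(X_{\Bbbk^\sep}))\neq 0$.
\end{mtheorem}

\begin{proof}
Let $F$ be the class of a fiber and let $F_j^++F_j^-$, $j=1,2,3$, be the fibers over the three roots.
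Put $D:=F_1^+-F_2^+$.
An element $g\in \Gal(\Bbbk^\sep/\Bbbk)$ that fixes $\sqrt a$ preserves all the $F_j^{\pm}$.
Any other element interchanges $F_j^+$ and $F_j^-$ for all $j$, and so it sends the class of $D$ to its opposite.
Hence we get a cocycle by assigning $0$ to the elements of the first kind and $D$ to those of the second kind.

Suppose that it is a coboundary.
Then $D\sim gE-E$ for some divisor $E$ and some $g$ of the second kind.
It follows that
\[
D\cdot F_j^+=E\cdot F_j^--E\cdot F_j^+\equiv E\cdot F \pmod 2
\]
for all $j$.
But $D\cdot F_1^+=-1$ and $D\cdot F_3^+=0$, a contradiction.
\end{proof}

We will construct retractions by means of the following form of the lifting criterion of \cite{Saltman}.

\begin{mtheorem}{\bf Lemma.}\label{lemma-lifting}
Let $\iota: U\to \Aff^m$ be a morphism, let $\OOO$ be the local ring of $\Aff^m$ at the image of the generic point of $U$, and let $\iota^*:\OOO\to \Bbbk(U)$ be the induced homomorphism.
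Assume that $\iota^*$ sends some point of $U(\OOO)$ to the generic point $(x,\,y+\alpha z)\in U(\Bbbk(U))$.
Then $X$ is retract rational.
\end{mtheorem}

\begin{proof}
The given $\OOO$-point spreads out to a morphism $r:V_0\to U$, where $V_0\subset\Aff^m$ is open and $U_0:=\iota^{-1}(V_0)$ is not empty.
The composition $r\circ\iota$ is the identity at the generic point, hence on $U_0$.
So the identity map of $U_0$ factors through the open subset $r^{-1}(U_0)\subset \Aff^m$.
\end{proof}

\section{Artin--Schreier polynomials}\label{section-additive}

\begin{say}\label{assumption-additive}
In this section $P=x^q-cx-b$ with $c\neq 0$.
It is separable because $P'=-c$.
In \ref{lemma-norm}--\ref{proposition-two-steps} we assume that $a$ is a square in $\Bbbk[T]/(T^{q-1}-c)$ but not in $\Bbbk$.
We denote by $A$ a local $\Bbbk$-algebra with maximal ideal $\mm$.
Congruences in $A$ and in $A[\alpha]$ are taken modulo the ideal generated by $\mm$.
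\end{say}

\begin{mtheorem}{\bf Lemma.}\label{lemma-norm}
There is a polynomial $h\in \Bbbk[\alpha][T]$ such that
\[
h(0)=1,\qquad h(T)\,\bar h(T)=1-c^{-1}T^{q-1}.
\]
\end{mtheorem}

\begin{proof}
Write the right hand side as a product of irreducible polynomials $g\in \Bbbk[T]$ with $g(0)=1$.
By assumption, the quadratic field $\Bbbk[\alpha]$ embeds into each field $\Bbbk[T]/(g)$.
Hence, over $\Bbbk[\alpha]$, each $g$ is a product of two conjugate factors with constant term $1$.
Choose one factor for each $g$ and multiply them.
\end{proof}

\begin{mtheorem}{\bf Lemma.}\label{lemma-one-step}
For any $x\in A$ and $s\in \mm$ there exist $x'\in A$ and $W\in A[\alpha]$ such that $x'\equiv x$, $W\equiv 1$, and
\[
(1-s^{q-1})\,P(x')=P(x)\N(W).
\]
\end{mtheorem}

\begin{proof}
Put
\[
\lambda:=s^{q-1},\qquad \tau:=\frac{P(x)}{c(1-\lambda)},\qquad x':=x-\lambda\tau,\qquad W:=h(s^q\tau).
\]
Clearly, $x'\equiv x$ and $W\equiv 1$.
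Since the polynomial $x^q-cx$ is additive,
\[
P(x')=P(x)+c\lambda\tau-\lambda^q\tau^q=c\tau-\lambda^q\tau^q
=c\tau\left(1-c^{-1}(s^q\tau)^{q-1}\right).
\]
By Lemma \ref{lemma-norm} the last expression is $c\tau\N(W)$.
It remains to multiply by $1-\lambda$.
\end{proof}

The factor $1-s^{q-1}$ has many zeros.
However, they cancel in pairs when the lemma is applied twice.

\begin{mtheorem}{\bf Proposition.}\label{proposition-two-steps}
For any $x\in A$ and $\sigma\in \mm$ there exist $x''\in A$ and $W\in A[\alpha]$ such that $x''\equiv x$, $W\equiv 1$, and
\[
P(x'')=(1+\sigma)\,P(x)\N(W).
\]
\end{mtheorem}

\begin{proof}
Put $s_1:=\sigma$ and $s_2:=\sigma/(1+\sigma)$.
Both elements lie in $\mm$.
Since $(1+\sigma)^q=1+\sigma^q$, we have
\begin{equation}\label{equation-cancel}
1-s_2^{q-1}=\frac{(1+\sigma)^q-\sigma^{q-1}(1+\sigma)}{(1+\sigma)^q}=\frac{1-\sigma^{q-1}}{(1+\sigma)^q}.
\end{equation}
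Lemma \ref{lemma-one-step} applied to $(x,s_1)$ gives a pair $(x',W_1)$.
Applied to $(x',s_2)$, it gives a pair $(x'',W_2)$.
Then $x''\equiv x$, and by \eqref{equation-cancel}
\[
P(x'')=\frac{P(x)\N(W_1W_2)}{(1-s_1^{q-1})(1-s_2^{q-1})}
=\frac{(1+\sigma)^q}{(1-\sigma^{q-1})^2}\,P(x)\N(W_1W_2).
\]
Since $q$ is odd, we can take
\[
W:=\frac{(1+\sigma)^{(q-1)/2}}{1-\sigma^{q-1}}\,W_1W_2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{theorem-additive}}]
The implication \ref{main-1}$\Rightarrow$\ref{main-2} is Lemma \ref{lemma-Brauer}.

Suppose that \ref{main-3} fails.
Then there is $\gamma\in\Bbbk^\sep$ such that $\gamma^{q-1}=c$ and $a$ is not a square in $\Bbbk(\gamma)$.
Since $q$ is odd, $P$ has a root $\theta$ of odd degree over $\Bbbk(\gamma)$.
So $a$ is not a square in $\Bbbk':=\Bbbk(\gamma,\theta)$.
On the other hand, $\gamma^q=c\gamma$, and therefore $\theta$, $\theta+\gamma$, $\theta-\gamma$ are three distinct roots of $P$ in $\Bbbk'$.
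By Lemma \ref{lemma-three-roots} the surface $X$ is not $H^1$-trivial.
This proves \ref{main-2}$\Rightarrow$\ref{main-3}.

Now assume \ref{main-3}.
If $a$ is a square in $\Bbbk$, then $X$ is rational.Otherwise we are in the situation of \ref{assumption-additive}.
Let $\iota: U\hookrightarrow\Aff^3$ be the inclusion and let $(\OOO,\mm)$ be the local ring of $\Aff^3$ at the generic point of $U$.
The function $P(x)$ is a unit of $\OOO$.
Put
\[
w:=y+\alpha z\in \OOO[\alpha],\qquad \sigma:=\frac{\N(w)}{P(x)}-1\in \mm.
\]
Let $x''$ and $W$ be given by Proposition \ref{proposition-two-steps} for $A=\OOO$.
Then
\[
P(x'')=(1+\sigma)P(x)\N(W)=\N(wW).
\]
Thus $(x'',wW)$ is a point of $U(\OOO)$ congruent to $(x,w)$.
By Lemma \ref{lemma-lifting} the surface $X$ is retract rational.
\end{proof}

\begin{say}{\bf Example.}\label{example-Frobenius}
Let $\Bbbk=\Bbbk_0(t)$ and $a=b=c=t$:
\[
y^2-tz^2=x^q-tx-t.
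\]
In $\Bbbk[T]/(T^{q-1}-t)$ we have $t=(T^{(q-1)/2})^2$.
Hence this surface is retract rational.
The polynomial $P$ is irreducible by Eisenstein's criterion.

If $\FF_q\subset \Bbbk_0$, then the roots of $P$ form an affine line $\theta+\FF_q\gamma$, where $\gamma^{q-1}=t$.
The degrees of $\theta$ and $\gamma$ over $\Bbbk$ are $q$ and $q-1$.
So the Galois group of $P$ is the Frobenius group $\FF_q\rtimes\FF_q^*$.
\end{say}

\begin{say}{\bf Example.}\label{example-dihedral}
Let $q=p$ and $c=a^{(p-1)/2}$, where $a$ is not a square.
The roots of $T^{p-1}-c$ are $j\sqrt a$, $j\in \FF_p^*$.
Thus the surface
\[
y^2-az^2=x^p-a^{(p-1)/2}x-b
\]
is retract rational.
If $P$ is irreducible, then its Galois group is dihedral of order $2p$.
For $p=3$ the discriminant of $P$ is $a$ modulo squares, which is the type of equation studied in \cite{BCTSSD}.
\end{say}

\section{Binomials}\label{section-multiplicative}

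\begin{say}
In this section $a=-1$ and $P=x^n-b$, where $b\neq0$ and $n\ge 3$ is an odd divisor of $q+1$.
The polynomial $P$ is separable because $p\nmid n$.
As before, $(A,\mm)$ is a local $\Bbbk$-algebra.
\end{say}

\begin{mtheorem}{\bf Lemma.}\label{lemma-binomial}
Let $\xi\in A^*$ and $s\in\mm$, and put $\lambda:=b\xi s^2$.
There exist $x'\in A$ and $W\in A[\alpha]$ such that $x'\equiv \xi$, $W\equiv 1$, and
\[
(1-\lambda)\,P(x')=P(\xi)\N(W).
\]
\end{mtheorem}

\begin{proof}
Put
\[
\Phi(\xi):=\frac{b^{(q+1)/n}}{\xi^q},\qquad x':=\frac{\xi-\lambda\Phi(\xi)}{1-\lambda}.
\]
Then $x'\equiv\xi$.
Let $\theta\in\Bbbk^\sep$ be a root of $P$.
We compute in $A\otimes_{\Bbbk}\Bbbk^\sep$.
Since $\theta^{q+1}=b^{(q+1)/n}$, we have
\[
\Phi(\xi)-\theta=-\theta\,(\xi-\theta)^q/\xi^q.
\]
Together with $b\theta=\theta^{n+1}$ this gives
\begin{equation}\label{equation-root}
(1-\lambda)(x'-\theta)=(\xi-\theta)-\lambda\left(\Phi(\xi)-\theta\right)=(\xi-\theta)\left(1+s^2\mu_\theta^2\right),
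\end{equation}
where $\mu_\theta:=\theta^{(n+1)/2}(1-\theta/\xi)^{(q-1)/2}$.
Note that $1+s^2\mu_\theta^2=\N(1+\alpha s\mu_\theta)$.
Put
\[
W:=(1-\lambda)^{-(n-1)/2}\prod_{\theta}(1+\alpha s\mu_\theta).
\]
This expression is symmetric in the roots of $P$, so $W\in A[\alpha]$ and $W\equiv 1$.
The product of the $n$ equalities \eqref{equation-root}, divided by $(1-\lambda)^{n-1}$, is the required identity.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{theorem-multiplicative}}]
Let $v,y,z$ be coordinates on $\Aff^3$.
Consider the morphism
\[
\iota: U\longrightarrow \Aff^3,\qquad (x,y,z)\longmapsto \left(x^{(n-1)/2},y,z\right).
\]
Let $\OOO$ be as in Lemma \ref{lemma-lifting}.
Its maximal ideal $\mm$ is the kernel of $\iota^*$, and $v$ is a unit.
Put $w:=y+\alpha z$ and define the following elements of $\OOO$:
\[
\xi:=\frac{\N(w)+b}{v^2},\qquad \rho:=\xi^{(n-1)/2},\qquad e:=\xi v\rho-b.
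\]
Then
\[
\iota^*\xi=x,\qquad \iota^*\rho=\iota^*v,\qquad \iota^*e=\iota^*\N(w)=P(x).
\]
In particular, $\xi$, $e$, $\N(w)$, and $P(\xi)$ are units, and
\[
s:=(v-\rho)/e\in\mm.
\]
By definition, $\N(w)=\xi v^2-b$ and $P(\xi)=\xi\rho^2-b$.
Hence
\begin{equation}\label{equation-composition}
\N(w)P(\xi)=(\xi v\rho-b)^2-b\xi(v-\rho)^2=e^2(1-b\xi s^2).
\end{equation}
Let $x'$ and $W$ be given by Lemma \ref{lemma-binomial} for these $\xi$ and $s$.
By \eqref{equation-composition},
\[
P(x')=\frac{P(\xi)\N(W)}{1-b\xi s^2}=\frac{e^2\N(W)}{\N(w)}=\N(w'),
\quad\text{where}\quad w':=\frac{e}{\N(w)}\,wW.
\]
So $(x',w')\in U(\OOO)$.
Since $x'\equiv\xi$ and $w'\equiv w$, the homomorphism $\iota^*$ sends this point to the generic point of $U$.
Now Lemma \ref{lemma-lifting} applies.
\end{proof}

\section{Applications}\label{section-applications}

\begin{proof}[Proof of Corollary \textup{\ref{corollary-degrees}}]
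In case \ref{degrees-1} take $X=X(t,\,x^q-tx-t)$, which is retract rational by Example \ref{example-Frobenius}.
In case \ref{degrees-2} put $n:=7-d$ and take $X=X(-1,\,x^n-t)$.
This surface is retract rational by Theorem \ref{theorem-multiplicative} with $q=p$.
Here $-1$ is not a square in $\FF_p(t)$ because $p\equiv 3\pmod 4$.

In both cases $a$ is not a square and $P$ is irreducible of degree $7-d\ge5$, over $\Bbbk$ as well as over its perfect closure.
The remaining assertions follow from Lemma \ref{lemma-minimal}.
\end{proof}

For binomials of prime power degree over $\FF_p(t)$ we again get an exact criterion.

\begin{mtheorem}{\bf Corollary.}\label{corollary-binomial}
Let $p\equiv 3\pmod 4$ and let $n>1$ be a power of an odd prime other than $p$.
For the surface $X=X(-1,\,x^n-t)$ over $\FF_p(t)$, the following conditions are equivalent:
$X$ is retract rational; $X$ is $H^1$-trivial; the order of $p$ in $(\ZZ/n\ZZ)^*$ is even.
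\end{mtheorem}

\begin{proof}
Denote this order by $m$.
If $m$ is even, then $p^{m/2}\equiv-1\pmod n$ because the group $(\ZZ/n\ZZ)^*$ is cyclic.
So $X$ is retract rational by Theorem \ref{theorem-multiplicative}.
If $m$ is odd, then $\FF_{p^m}(t^{1/n})$ contains all the roots of $x^n-t$ and does not contain $\sqrt{-1}$.
So $X$ is not $H^1$-trivial by Lemma \ref{lemma-three-roots}.
We conclude by Lemma \ref{lemma-Brauer}.
\end{proof}

\begin{mtheorem}{\bf Corollary.}\label{corollary-WA}
Let $X=X(a,P)$ satisfy either the equivalent conditions of Theorem \textup{\ref{theorem-additive}} or the hypotheses of Theorem \textup{\ref{theorem-multiplicative}}.
Let $S$ be a finite set of pairwise inequivalent non-trivial absolute values on $\Bbbk$.
Then $X(\Bbbk)$ is dense in $\prod_{\nu\in S}X(\Bbbk_\nu)$.
\end{mtheorem}

\begin{proof}
Let $U_0\subset X$ and $V\subset\Aff^3$ be dense open subsets with morphisms $\iota:U_0\to V$ and $r:V\to U_0$ such that $r\circ\iota=\mathrm{id}$.
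As $X$ is smooth, $U_0(\Bbbk_\nu)$ is dense in $X(\Bbbk_\nu)$.
Given points $M_\nu\in U_0(\Bbbk_\nu)$, choose $M\in V(\Bbbk)$ close to all the $\iota(M_\nu)$.
Then $r(M)$ is close to all the $M_\nu$.
\end{proof}

\begin{say}{\bf Remark.}\label{remark-char-0}
The substitution of Lemma \ref{lemma-one-step} has the same shape as that of Lemma \ref{lemma-binomial}:
\[
x'=\frac{x-\lambda\Phi(x)}{1-\lambda},\qquad\text{now with}\quad \Phi(x)=\frac{x^q-b}{c}.
\]
In both cases $\Phi:\PP^1\to\PP^1$ is purely inseparable and fixes the roots of $P$.
So, for each root $\theta$, the divisor $\Phi^*(\theta)-(\theta)$ is twice an effective divisor.
In characteristic $0$, a map of degree $\delta>1$ with this property at $n$ points satisfies $n(\delta-1)/2\le 2\delta-2$ by the Hurwitz formula, whence $n\le 4$.
Thus the construction does not lift to characteristic $0$ when $K_X^2\le 2$.
\end{say}

\end{document}
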